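\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Conjecture}[Theorem]{Conjecture}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\MM}{\mathbb{M}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\Gr}{\mathcal{G}r}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Cl}{Cl}

\title[Frobenius splitting and Witt vector Schubert varieties]{On a Frobenius splitting conjecture for spherical Schubert varieties in the Witt vector affine Grassmannian}
\author{Claude}
\date{Autonomous unpublished manuscript}

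\begin{document}

\begin{abstract}
We consider spherical Schubert varieties in the affine Grassmannian of a $p$-adic field. Their modular description determines them only up to perfection, and Zhu conjectured that they have Cohen--Macaulay, Frobenius split scheme structures. We disprove the Frobenius splitting statement: for every $p$ there are spherical Schubert varieties on which no scheme structure of finite type is Frobenius split. We also find Schubert singularities which are not $F$-regular for any scheme structure, and which therefore have no counterpart in equal characteristic.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Scheme structures on spherical Schubert varieties}

A spherical Schubert variety $\overline{\Gr^\lambda}$ parametrizes modifications of the trivial $G$-bundle whose poles are bounded by $\lambda$. This description, due to Finkelberg and Mirkovi\'c \cite{FM}, gives the right points, and the problem is to pass from the points to the right scheme. Kamnitzer, Muthiah and Weekes \cite{KMW} studied this problem for the affine Grassmannian of a Laurent series field. They showed that the pole conditions define a reduced scheme exactly when they define a Cohen--Macaulay one, and they used Frobenius splitting to deduce new cases from known ones. Reducedness was later proved for $SL_n$ \cite{KMWY}, and Besson, Hong and Yu have shown that it fails outside types A and C \cite{BHY1,BHY2}. The reduced varieties themselves are always well behaved. In characteristic $p$, for $G$ simply-connected or $G=GL_n$, they are Cohen--Macaulay and Frobenius split \cite{F}, and even globally $F$-regular \cite{C}.

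Now replace the Laurent series field by a complete discretely valued field $K$ of characteristic zero, with algebraically closed residue field $k$ of characteristic $p$. The same pole conditions make sense on perfect $k$-algebras. By work of Zhu \cite{Z} and Bhatt--Scholze \cite{BS}, they define the perfection of a projective variety, which we again denote by $\overline{\Gr^\lambda}$ (see \cite{LRVW} for related moduli problems). Nilpotents are no longer an issue. Instead, there are many varieties with this perfection. We call them \emph{models} of $\overline{\Gr^\lambda}$, and the problem is to find a good one.

Zhu constructed a distinguished model and conjectured that it is Cohen--Macaulay and Frobenius split \cite[Appendix B]{Z}. In particular, this would imply the following.

\begin{Conjecture}\label{conj}
For every dominant coweight $\lambda$, some model of $\overline{\Gr^\lambda}$ is Frobenius split.
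\end{Conjecture}

The closest positive result that we know is due to Cass and Louren\c{c}o \cite{CL}. They prove that sufficiently small Schubert varieties in the Witt vector affine flag variety have globally $+$-regular models. This property is weaker than global $F$-regularity, and it is natural to ask whether it holds in general.

\subsection{Non-splitting results}

We show that both properties fail, for every $K$. Put
$$ r=[K(\mu_p):K]\le p-1 .$$
In Section \ref{sec:class} we attach to $K$ a positive integer $m_0$. If $p=2$ and $K=W(k)[1/2]$, then $r=1$ and $m_0=3$. Our main result is the following.

\begin{Theorem}\label{th:split}
Let $\lambda$ be a dominant coweight for $GL_n$, and put $m=\lambda_r-\lambda_{r+1}$. If $m\ge m_0$ and $n\ge r^2(m-1)+3r$, then no model of $\overline{\Gr^\lambda}$ is Frobenius split.
\end{Theorem}

\noindent Thus Conjecture \ref{conj} is false for every $p$. Over $W(k)$ with $p=2$, it fails for $GL_5$ and $\lambda=(3,0,0,0,0)$.

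For global $+$-regularity we need no upper bound on $m$.

\begin{Theorem}\label{th:plus}
Let $n\ge 3r$, and let $\lambda$ be a dominant coweight for $GL_n$ with $\lambda_r-\lambda_{r+1}\ge m_0$. Then no model of $\overline{\Gr^\lambda}$ is globally $+$-regular. In particular, no model is globally $F$-regular.
\end{Theorem}

\noindent There are similar examples for every split group whose Dynkin diagram contains $A_{3r-1}$ (Proposition \ref{prop:groups}). We prove both theorems for the open orbit $\Gr^\lambda$, so they also apply to any resolution which is an isomorphism over this orbit.

\subsection{Singularities}
One might still hope that the singularities are the same as in equal characteristic. This is also false.

\begin{Theorem}\label{th:local}
Let $n\ge 6r$ and $m\ge m_0$, and let $\lambda=(m^r,0^{n-2r},(-m)^r)$. For any model of $\overline{\Gr^\lambda}$, the local ring at the base point is not a splinter. In particular, it is not weakly $F$-regular.
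\end{Theorem}

\noindent Consequently, this singularity is not smoothly equivalent to the perfection of any strongly $F$-regular singularity (Corollary \ref{cor:equiv}).

We do not settle the Cohen--Macaulay part of Zhu's conjecture. Also, if $K$ is unramified and $n$ is fixed, then our results say nothing about large primes $p$.

\subsection{Overview}
All three theorems come from cohomology classes $y\in H^j(\Gr^\lambda,\cO)$, with $j>0$, which are nonzero and fixed by Frobenius. In Section \ref{sec:fixed} we explain what such a class obstructs. That it is killed by a finite cover is a principle going back to Hochster and Huneke \cite{HH1}. To rule out Frobenius splittings, we use a class which vanishes locally on $\overline{\Gr^\lambda}$ but not globally.

In Section \ref{sec:class} we construct a Frobenius-fixed characteristic class for $GL_r$ over the ring of integers of $K$. This is the only step which uses that $K$ has characteristic zero. Over $W(k)$ with $p=2$ it is a short computation with Witt vectors. In general we tilt an \'etale Chern class, and we detect it on a subgroup of order $p$, as in Quillen's work \cite{Q}.

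In Section \ref{sec:rect} we evaluate this class for rectangular coweights. The passage from group cohomology to the cohomology of a quotient is borrowed from modular invariant theory \cite{ES,Ke}. Section \ref{sec:more} completes the proofs of Theorems \ref{th:split} and \ref{th:plus}, and Section \ref{sec:local} proves Theorem \ref{th:local}.

\section{Orbit closures and their models}

\subsection{Notation}
Let $\fo$ be the ring of integers of $K$, let $\pi$ be a uniformizer, and put $\fo_m=\fo/\pi^m$. For a perfect $k$-algebra $R$, put $\fo(R)=W(R)\otimes_{W(k)}\fo$. Its elements have unique expansions $\sum_{i\ge0}[a_i]\pi^i$ with $a_i\in R$. In this way we regard the space of matrices $M_{a\times b}(\fo_m)$ as a perfect affine space, and
$$\Gamma_m=GL_r(\fo_m),\qquad \Gamma=GL_r(\fo)=\varprojlim\Gamma_m$$
as perfect affine group schemes over $k$.

A variety is an integral separated $k$-scheme of finite type, and a perfect variety is the perfection of a variety. We write $k(Y)$ for the function field of $Y$, and $F$ for the absolute Frobenius.

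\subsection{Modular description}
Except in Section \ref{sec:groups}, we take $G=GL_n$. The $R$-points of $\Gr$ are the finite projective $\fo(R)$-submodules $L\subset \fo(R)[1/p]^n$ with $L[1/p]=\fo(R)[1/p]^n$. The base point is $L_0=\fo^n$, with basis $e_1,\dots,e_n$.

For $\lambda=(\lambda_1\ge\dots\ge\lambda_n)$, let $\Gr^\lambda$ be the $GL_n(\fo)$-orbit of $\pi^\lambda L_0$. Its closure $\overline{\Gr^\lambda}$ is defined by the conditions
$$\textstyle\bigwedge^iL\subset\pi^{\lambda_{n-i+1}+\dots+\lambda_n}\bigwedge^iL_0\qquad(1\le i\le n),$$
with equality for $i=n$.

We recall the following facts from \cite{Z,BS}. The scheme $\overline{\Gr^\lambda}$ is the perfection of a projective variety, and it is the union of the orbits $\Gr^\mu$ with $\mu\le\lambda$. The orbit $\Gr^\mu$ is the perfection of a smooth variety of dimension $\sum_{i<j}(\mu_i-\mu_j)$. In particular, the complement of $\Gr^\lambda$ in $\overline{\Gr^\lambda}$ has codimension at least two.

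\subsection{Models}\label{sec:models}
A \emph{model} of a perfect variety $Y$ is a variety $Y'$ together with an identification of its perfection with $Y$. The two schemes have the same topological space, and $\cO_{Y'}\subset\cO_Y$. If $Y'$ is normal, then $\cO_{Y'}=\cO_Y\cap k(Y')$.

We will use the following construction twice. Let $E\subset k(Y)$ be a finitely generated extension of $k$ whose perfection is $k(Y)$. Choose a model $Y_0$. After replacing $\cO_{Y_0}$ by its subsheaf of $p^a$-th powers, we have $k(Y_0)\subset E$, and this extension is finite. Let $Y_E$ be the normalization of $Y_0$ in $E$. It is a normal variety, and it is projective if $Y_0$ is. Over any normal open subset of $Y$, it is the model with structure sheaf $\cO_Y\cap E$.

A variety $Z$ is \emph{Frobenius split} if $\cO_Z\to F_*\cO_Z$ splits as a map of $\cO_Z$-modules. An integral excellent scheme $Z$ is a \emph{splinter} if $\cO_Z\to g_*\cO_C$ splits for every finite surjection $g:C\to Z$. For varieties, this is the same as being \emph{globally $+$-regular}. Globally $F$-regular varieties and weakly $F$-regular local rings are splinters \cite{BMP,HH2}.

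Both properties pass to open subsets. For splinters, this is because a finite cover of an open subset is dominated by the restriction of the normalization of $Z$ in a finite field extension.

\begin{Lemma}\label{lem:descent}
Let $Y$ be a normal perfect variety, and let $Y'$ be a model which is Frobenius split (respectively, a splinter).
\begin{enumerate}
\item The variety $Y'$ is normal.
\item Let $\rho:Y\to B$ be a surjective morphism to a normal perfect variety, with $\rho_*\cO_Y=\cO_B$. Then $B$ has a model which is Frobenius split (respectively, a splinter).
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) A splinter is normal, as we see by applying the definition to its normalization. Suppose instead that $\phi$ is a Frobenius splitting, and extend it to $k(Y')$. If $f$ is a local section of $\cO_Y\cap k(Y')$, then $f^{p^e}\in\cO_{Y'}$ for some $e$. Hence $f=\phi^e(f^{p^e})\in\cO_{Y'}$.

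(2) The field $E=k(Y')\cap k(B)$ is finitely generated, being a subfield of $k(Y')$, and its perfection is $k(B)$. The model $B'=B_E$ satisfies
$$\rho_*\cO_{Y'}=\cO_B\cap k(Y')=\cO_{B'} .$$
So a Frobenius splitting of $Y'$ pushes forward to one of $B'$. If $Y'$ is a splinter and $g:C\to B'$ is a finite surjection, choose a splitting for $C\times_{B'}Y'\to Y'$. Pulling back functions from $C$, applying this splitting and pushing forward, we get a retraction $g_*\cO_C\to\rho_*\cO_{Y'}=\cO_{B'}$.
\end{proof}

\section{Frobenius-fixed cohomology classes}\label{sec:fixed}

We call a class $y\in H^j(Z,\cO)$ \emph{fixed} if $Fy=y$. By the Artin--Schreier sequence, the fixed classes form the image of $H^j_\et(Z,\FF_p)$. They do not depend on the choice of model.

\begin{Lemma}\label{lem:transfer}
If $Y'$ is a model of $Y$, then $H^j(Y',\cO)\to H^j(Y,\cO)$ is bijective on fixed classes.
\end{Lemma}

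\begin{proof}
The target is the direct limit of the source under $F$. A fixed class which is killed by a power of $F$ is zero, so the map is injective on fixed classes. If $y$ is fixed in the limit, then $y=F^ay$ is the image of some $z$, and $F^b(Fz-z)=0$ for some $b$. Then $F^bz$ is fixed and maps to $y$.
\end{proof}

\begin{Lemma}\label{lem:splinter}
Let $U$ be an open subset of a Noetherian splinter of characteristic $p$. For $j>0$, every fixed class in $H^j(U,\cO)$ is zero.
\end{Lemma}

\begin{proof}
By \cite[Theorem 1.1]{Bh}, on a Noetherian excellent scheme every cohomology class of positive degree with coefficients in a finite flat commutative group scheme is killed by a finite surjection. Applying this to $\FF_p$, we see that a fixed class is killed by a finite surjection $C\to U$. But $H^j(U,\cO)\to H^j(C,\cO)$ is injective, since $U$ is a splinter.
\end{proof}

A Frobenius split variety can have nonzero fixed classes, as an ordinary elliptic curve shows. So for Theorem \ref{th:split} we need a finer criterion.

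We recall some facts from \cite[Chapter 1]{BK} and \cite{SS}. A Frobenius splitting $\phi$ of a normal variety $Z$ determines an effective Weil divisor $\Delta\sim(1-p)K_Z$. If $0\le D\le(1+p+\dots+p^{e-1})\Delta$, then $\phi^e$ extends to a splitting of $\cO_Z\to F^e_*\cO_Z(D)$.

\begin{Proposition}\label{prop:criterion}
Let $Z$ be a normal projective variety. Assume that $Z$ has an open subset $C$ which is a model of a perfect affine space, and that $Z\setminus C$ has exactly one component of codimension one.

Let $U\subset Z$ be open, and let $y\in H^j(U,\cO)$ be a nonzero fixed class. If $Z$ is covered by open sets $V$ such that $y|_{U\cap V}=0$, then $Z$ is not Frobenius split.
\end{Proposition}

\begin{proof}
Let $d=\dim Z$, and let $H$ be the codimension one component of $Z\setminus C$. We first describe the class group $\Cl(Z)$.

A prime divisor $D\subset C$ is the zero set of an irreducible polynomial $f\in k[x_1,\dots,x_d]$. Some power $f^{p^a}$ is regular on $C$, and its divisor is a multiple of $D$. The multiple is a power of $p$, because a uniformizer at $D$ has a $p$-power lying in $k(x_1,\dots,x_d)$. So every element of $\Cl(Z)$ has a $p$-power multiple in $\ZZ H$. Nonzero effective divisors have positive degree, and we conclude:
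\begin{enumerate}
\item[(a)] every torsion element of $\Cl(Z)$ has $p$-power order;
\item[(b)] every nonzero effective divisor has a multiple which is an ample Cartier divisor.
\end{enumerate}
Now suppose that $Z$ has a Frobenius splitting, with divisor $\Delta$.

\smallskip
\noindent{\bf Case $\Delta=0$:}
Here $(p-1)K_Z\sim0$, so $K_Z\sim 0$ by (a). By duality, $H^d(Z,\cO)$ is one-dimensional. Frobenius acts injectively on it, so it contains a nonzero fixed class. Hence $H^d_\et(Z,\FF_p)\ne0$. Consider the exact sequence
$$H^d_c(C,\FF_p)\to H^d_\et(Z,\FF_p)\to H^d_\et(Z\setminus C,\FF_p).$$
The last term vanishes, because $Z\setminus C$ is proper of dimension less than $d$. The first term is $H^d_c(\mathbb A^d,\FF_p)$. It vanishes because $\PP^d$ and $\PP^{d-1}$ both have the $\FF_p$-cohomology of a point. This is a contradiction.

\smallskip
\noindent{\bf Case $\Delta\ne0$:}
By (b), some multiple $D$ of $\Delta$ is an ample Cartier divisor. Let $\iota:U\to Z$ be the inclusion. By hypothesis, $y$ defines the zero section of $R^j\iota_*\cO_U$. Since $Z\setminus D$ is affine, $y$ therefore vanishes in
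$$H^j(U\setminus D,\cO)=\varinjlim_N H^j(U,\cO(ND)).$$
Choose $N$ such that $y$ vanishes in $H^j(U,\cO(ND))$. For large $e$, the map $\cO_Z\to F^e_*\cO_Z(ND)$ splits, so it is injective on $H^j(U,-)$. It sends $y$ to the image of $F^ey=y$ in $H^j(U,\cO(ND))$, which is zero. So $y=0$, again a contradiction.
\end{proof}

\section{A characteristic class in mixed characteristic}\label{sec:class}

For an affine group scheme $\Lambda$ over $k$, the group cohomology $H^*(\Lambda,k)$ is the cohomology of the cosimplicial ring $\cO(\Lambda^\bullet)$. The $p$-th power map on this ring induces a ring endomorphism $F$ of $H^*(\Lambda,k)$, so we can again speak of fixed classes.

\begin{Theorem}\label{th:class}
There are an integer $m_0\ge1$ and a fixed class in $H^{2r}(\Gamma_{m_0},k)$ whose pullback $y_m\in H^{2r}(\Gamma_m,k)$ is not nilpotent for any $m\ge m_0$. If $p=2$ and $\fo=W(k)$, then we may take $m_0=3$.
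\end{Theorem}

\subsection{The case $p=2$ and $\fo=W(k)$}
Write an element of $\Gamma_3=W_3^\times$ as
$$g=[c]\,(1+2[a]+4[b]).$$
We have $[a]+[a']\equiv[a+a']+2[(aa')^{1/2}] \pmod 4$. Hence the product $gg'$ has coordinates
\begin{equation}\label{eq:law}
a''=a+a',\qquad b''=b+b'+aa'+(aa')^{1/2}.
\end{equation}
By the first equation, $(aa')^{1/2}$ is a $2$-cocycle. By the second, it is cohomologous to its square $aa'$. So its class is fixed.

The element $-1=1+2+4+\cdots$ has $a=1$. Thus, for any $m\ge3$, our class restricts on $\{\pm1\}\subset\Gamma_m$ to the square of the generator of the polynomial ring $H^*(\ZZ/2,k)$. This proves Theorem \ref{th:class} in this case.

\begin{Remark}
For $k[t]/t^3$, the term $(aa')^{1/2}$ is absent from \eqref{eq:law}, and the same computation shows that the class is zero.
\end{Remark}

\subsection{The general case}
We use the following results of Scholze \cite[Theorems 3.7, 5.2, 7.12 and Proposition 7.13]{Sch}. Tilting is an equivalence on perfectoid algebras over a perfectoid field, and it preserves finite field extensions. It induces an equivalence of \'etale sites, functorially in the perfectoid space. Finally, the structure sheaf of an affinoid perfectoid space has no higher \'etale cohomology.

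Let $K_\infty$ be the completion of $K(\mu_{p^\infty})$. It is a finite extension of the completion of $W(k)[1/p](\mu_{p^\infty})$, which is a perfectoid field whose tilt is the completed perfection of $k((t))$. So $K_\infty^\flat$ is the completed perfection of a finite separable extension of $k((t))$. As $k$ is algebraically closed, this extension has the form $k((s))$.

For a perfect $k$-algebra $R$, put
$$A(R)=\big(W(R)\,\widehat\otimes_{W(k)}\,\cO_{K_\infty}\big)[1/p].$$
This is an $\fo(R)$-algebra. Before inverting $p$, it is flat over $\cO_{K_\infty}$ and its reduction modulo $p$ is $R\otimes_k\cO_{K_\infty}/p$. Hence $A(R)$ is a perfectoid $K_\infty$-algebra, with tilt
$$A(R)^\flat=R\,\widehat\otimes_k\,K_\infty^\flat .$$
The elements of $A(R)^\flat$ are the series $\sum_{i\in\ZZ[1/p]}a_is^i$, with $a_i\in R$, which have finitely many nonzero terms below any given bound. The constant term
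$$\operatorname{ct}:A(R)^\flat\to R,\qquad \textstyle\sum a_is^i\mapsto a_0,$$
is additive and functorial in $R$, and it commutes with Frobenius.

For a cosimplicial perfect $k$-algebra $R^\bullet$, write $A^\bullet=A(R^\bullet)$. We obtain a map
\begin{align*}
\tau:\ H^*_\et(\Spec A^\bullet,\FF_p)&\to H^*_\et(\Spa A^\bullet,\FF_p)\cong H^*_\et(\Spa A^{\bullet\flat},\FF_p)\\
&\to H^*_\et(\Spa A^{\bullet\flat},\cO)=H^*(A^{\bullet\flat})\xrightarrow{\ \operatorname{ct}\ }H^*(R^\bullet),
\end{align*}
which is functorial in $R^\bullet$. Its image consists of fixed classes, because Frobenius acts trivially on the subsheaf $\FF_p\subset\cO$.

\begin{proof}[Proof of Theorem \ref{th:class}]
Take $R^\bullet=\cO(\Gamma^\bullet)$. The universal matrices over $\fo(R^\bullet)$ define a morphism from $\Spec A^\bullet$ to the simplicial classifying scheme of $GL_r$ over $K_\infty$. Choose an isomorphism $\mu_p\cong\FF_p$ over $K_\infty$. Let $c_r\in H^{2r}_\et(\Spec A^\bullet,\FF_p)$ be the pullback of the top Chern class. Then
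$$y=\tau(c_r)\in H^{2r}(\Gamma,k)$$
is a fixed class.

We claim that $y$ is not nilpotent. The ring of integers of $K(\mu_p)$ is free of rank $r$ over $\fo$. Multiplication by a primitive $p$-th root of unity therefore gives an element $\sigma\in\Gamma(k)$ of order $p$, all of whose eigenvalues are primitive $p$-th roots of unity. Let $\Sigma=\langle\sigma\rangle$. By functoriality, the restriction of $y$ to $\Sigma$ is obtained by applying the same construction to $\cO(\Sigma^\bullet)$. So it is the constant term of a class
$$z\in H^{2r}(\Sigma,K_\infty^\flat)=H^{2r}(\Sigma,\FF_p)\otimes K_\infty^\flat .$$

We can compute $z$ after extending $K_\infty$ to a completed algebraic closure. All the simplicial spaces in the definition of $\tau$ then become the nerve of $\Sigma$. So $z=c\otimes1$, where $c\in H^{2r}(\Sigma,\FF_p)$ is the top Chern class of our representation of $\Sigma$. This representation is a sum of $r$ nontrivial characters. Hence $c$ is a product of $r$ nonzero elements of $H^2(\Sigma,\FF_p)$, and it is not nilpotent. The claim follows.

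Finally, $\cO(\Gamma^\bullet)=\varinjlim\cO(\Gamma_m^\bullet)$, so $H^*(\Gamma,k)=\varinjlim H^*(\Gamma_m,k)$. Choose $m_0$ large enough that $y$ comes from $\Gamma_{m_0}$ and the equation $Fy=y$ holds there. Each $y_m$ maps to $y$, so it is not nilpotent.
\end{proof}

\section{Calculations for rectangular coweights}\label{sec:rect}

Fix $m\ge m_0$. A Zariski locally trivial $\Gamma_m$-torsor $P\to Q$ determines a ring homomorphism $H^*(\Gamma_m,k)\to H^*(Q,\cO)$, given by evaluating cocycles on transition functions. It commutes with $F$ and with pullback of torsors.

\subsection{Non-vanishing}

\begin{Lemma}\label{lem:inj}
Let $\MM$ be an affine open subset of a perfect affine space, with an action of $\Gamma_m$ which fixes a $k$-point. Let $P\subset\MM$ be an invariant open subset whose complement has codimension at least $c\ge2$. Suppose that $P\to Q$ is a Zariski locally trivial $\Gamma_m$-torsor. Then $H^j(\Gamma_m,k)\to H^j(Q,\cO)$ is injective for $j<c$.
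\end{Lemma}

\begin{proof}
We have $H^0(P,\cO)=\cO(\MM)$, and $H^b(P,\cO)=0$ for $0<b<c-1$. Indeed, this holds for a smooth model by depth, and it passes to the perfection. Consider the descent spectral sequence
$$E_2^{a,b}=H^a(\Gamma_m,H^b(P,\cO))\Longrightarrow H^{a+b}(Q,\cO).$$
A differential ending at $E^{j,0}$ starts in a row $b$ with $1\le b\le j-1$. These rows vanish when $j<c$, so $H^j(\Gamma_m,\cO(\MM))\to H^j(Q,\cO)$ is injective. Evaluation at the fixed point splits the map of $\Gamma_m$-modules $k\to\cO(\MM)$, and the result follows.
\end{proof}

Let $n\ge 3r$ and $\varpi_r=(1^r,0^{n-r})$. Write
$$B=\Gr^{m\varpi_r},\qquad X=\overline{\Gr^{m\varpi_r}} .$$
The points of $B$ are the lattices $L\subset L_0$ with $L_0/L\cong\fo_m^r$. Thus $B=P/\Gamma_m$, where $P\subset M_{r\times n}(\fo_m)$ consists of the matrices which have rank $r$ modulo $\pi$.

For a subset $J\subset\{1,\dots,n\}$ of size $r$, let $C_J\subset B$ be the open set where $\{e_i: i\in J\}$ is a basis of $L_0/L$. It is isomorphic to the perfect affine space $M_{r\times(n-r)}(\fo_m)$, and $P\to B$ is trivial over it. The complement $B\setminus C_J$ is an irreducible divisor, since its preimage in $P$ is the locus where one $r\times r$ minor vanishes modulo $\pi$.

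Let $y_B\in H^{2r}(B,\cO)$ be the image of $y_m$. It is a fixed class.

\begin{Proposition}\label{prop:nonzero}
If $2r\ell\le n-r$, then $y_B^\ell\ne0$.
\end{Proposition}

\begin{proof}
The complement of $P$ in $M_{r\times n}(\fo_m)$ has codimension $n-r+1$, and $\Gamma_m$ fixes the zero matrix. Apply Lemma \ref{lem:inj} to the nonzero class $y_m^\ell$.
\end{proof}

\subsection{Local vanishing}
The range in Proposition \ref{prop:nonzero} grows with $n$. In contrast, the cohomological dimension of $B$ locally on $X$ is bounded independently of $n$.

\begin{Lemma}\label{lem:cover}
Suppose that $n\ge mr$. Then $X$ is covered by open sets $X_I$ such that $B\cap X_I$ has an affine morphism to a perfect variety of dimension $r^2(m-1)$.
\end{Lemma}

\begin{proof}
For a subset $I\subset\{1,\dots,n\}$ of size $mr$, let $X_I$ be the locus where $\{e_i:i\in I\}$ generates $L_0/L$. It is open by Nakayama's lemma. These sets cover $X$, because $L_0/L$ has length $mr$ at every point of $X$.

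For $L\in B\cap X_I$, the space $L_0/(L+\pi L_0)$ is an $r$-dimensional quotient of $k^I$. This defines a morphism from $B\cap X_I$ to a perfect Grassmannian of dimension $r(mr-r)$. The preimages of the standard charts are the sets $C_J$ with $J\subset I$, so the morphism is affine.
\end{proof}

\begin{Theorem}\label{th:rect}
No model of $B$ is a splinter. If $n\ge r^2(m-1)+3r$, then no model of $B$ is Frobenius split.
\end{Theorem}

\begin{proof}
Since $n\ge3r$, we have $y_B\neq0$. So the first statement follows from Lemmas \ref{lem:transfer} and \ref{lem:splinter}.

For the second, suppose that $B'$ is a Frobenius split model. It is normal by Lemma \ref{lem:descent}. Let $Z=X_{k(B')}$, as in Section \ref{sec:models}. This is a normal projective variety which contains $B'$ as an open subset, with complement of codimension at least two. The splitting therefore extends to $Z$. Any of the sets $C_J$ gives an open subset of $Z$ as required in Proposition \ref{prop:criterion}.

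Choose $\ell$ with
$$r^2(m-1)<2r\ell\le r^2(m-1)+2r\le n-r .$$
By Proposition \ref{prop:nonzero} and Lemma \ref{lem:transfer}, the class $y_B^\ell$ comes from a nonzero fixed class $y\in H^{2r\ell}(B',\cO)$.

Since $n\ge mr$, we can cover $Z$ by affine open sets $V$, each lying over some $X_I$. The intersections $C_J\cap V$ are affine, so the morphism of Lemma \ref{lem:cover} remains affine on $B\cap V$. Hence $H^{2r\ell}(B\cap V,\cO)=0$. By Lemma \ref{lem:transfer}, $y$ vanishes on $B'\cap V$. Now Proposition \ref{prop:criterion} shows that $Z$ is not Frobenius split, a contradiction.
\end{proof}

\section{Passing to other cases}\label{sec:more}

\subsection{Other coweights}
Let $\lambda$ be dominant with $\lambda_r-\lambda_{r+1}=m$. The stabilizer of $\pi^\lambda L_0$ is
$$H_\lambda=\{g\in GL_n(\fo): g_{ij}\in\pi^{\lambda_i-\lambda_j}\fo\ \text{ for } i<j\}.$$
It is contained in $H=H_{m\varpi_r}$, so we have an equivariant surjection $\rho:\Gr^\lambda\to B$.

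\begin{Lemma}\label{lem:push}
We have $\rho_*\cO_{\Gr^\lambda}=\cO_B$.
\end{Lemma}

\begin{proof}
Teichm\"uller expansions give sections of $GL_n(\fo)\to B$ over the sets $C_J$, so $\rho$ is Zariski locally trivial. Its fibre is $\Phi=Hx$, where $x=\pi^\lambda L_0$. We must show that every function on $\Phi$ is constant, and we can do this on $k$-points. The set
$$S=\{h\in H: f(ghx)=f(gx)\ \text{ for all } g\in H,\ f\in\cO(\Phi)\}$$
is a subgroup containing $H_\lambda$. In particular, it contains all lower triangular matrices in $GL_n(\fo)$. We show that $S=H$.

Write $u_{ij}(a)$ for the elementary matrices and $w_{ij}$ for the transpositions. Let $i<j$, with either $j\le r$ or $i>r$. For $z\ne0$, the matrix $u_{ij}([z])$ is the product of $u_{ji}([z^{-1}])\,w_{ij}$ and a lower triangular matrix. So
$$u_{ij}([z])\,x=u_{ji}([z^{-1}])\,w_{ij}\,x ,$$
and $z\mapsto u_{ij}([z])x$ extends to a morphism from the perfect projective line to $\Phi$. Functions are constant on every translate of this curve, so $u_{ij}(1)\in S$. Conjugating by diagonal matrices and taking products, we get $u_{ij}(\fo)\subset S$. Hence $S$ contains $GL_r(\fo)\times GL_{n-r}(\fo)$.

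The group $S$ also contains $u_{r,r+1}(\pi^m\fo)\subset H_\lambda$. Conjugating by permutations, we see that it contains $u_{ij}(\pi^m\fo)$ whenever $i\le r<j$. By block Gauss decomposition, the elements we have found generate $H$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:split} and \ref{th:plus}]
A model of $\overline{\Gr^\lambda}$ which is Frobenius split, or a splinter, restricts to such a model of $\Gr^\lambda$. By Lemmas \ref{lem:descent} and \ref{lem:push}, we obtain such a model of $B$. This contradicts Theorem \ref{th:rect}.
\end{proof}

\subsection{Other groups}\label{sec:groups}

\begin{Proposition}\label{prop:groups}
Let $G$ be a split reductive group over $\fo$. Suppose that the simple roots $\alpha_1,\dots,\alpha_{n-1}$ form a subdiagram of type $A_{n-1}$, with $n\ge3r$. Let $\lambda$ be a dominant coweight with $\langle\lambda,\alpha_i\rangle=0$ for $1\le i<n$, $i\ne r$, and with $\langle\lambda,\alpha\rangle\ge m_0$ for every other simple root $\alpha$. Then no model of $\overline{\Gr^\lambda}$ is globally $+$-regular.
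\end{Proposition}

\begin{proof}
Let $\widetilde G$ be the simply-connected cover of the derived group, so that $\Gr^\lambda$ is a $\widetilde G(\fo)$-orbit. Let $M\subset\widetilde G$ be the Levi subgroup centralizing $\lambda$. The stabilizer of $\pi^\lambda$ reduces modulo $\pi^{m_0}$ into the negative parabolic subgroup with Levi factor $M$. So it maps to $M(\fo_{m_0})$.

The fundamental weight attached to $\alpha_1$ is the highest weight of a rank $r$ representation of $M$. We thus get a $\Gamma_{m_0}$-torsor on $\Gr^\lambda$, and hence a fixed class in $H^{2r}(\Gr^\lambda,\cO)$. The $SL_n(\fo)$-orbit of $\pi^\lambda$ is a copy of $B$, with $m=\langle\lambda,\alpha_r\rangle$. Our class restricts there to $y_B\ne0$. Now apply Lemmas \ref{lem:transfer} and \ref{lem:splinter}.
\end{proof}

\begin{Remark}
If $K$ contains $\mu_p$, for example if $p=2$, this applies to every simple type except $A_1$, $B_2$ and $G_2$.
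\end{Remark}

\section{Singularities at the base point}\label{sec:local}

Let $n\ge 6r$ and $m\ge m_0$, and let $\lambda=(m^r,0^{n-2r},(-m)^r)$. In this case $\rho:\Gr^\lambda\to B$ is given by $\rho(L)=L\cap L_0$. We show that $\rho^*y_B$ survives in every neighbourhood of the base point.

\begin{Proposition}\label{prop:local}
For every open neighbourhood $V$ of $L_0$ in $\overline{\Gr^\lambda}$, the restriction of $\rho^*y_B$ to $V\cap\Gr^\lambda$ is nonzero.
\end{Proposition}

\begin{proof}
Write $n=a+b$ with $a,b\ge3r$. Define a morphism
$$u:M_{a\times b}(\fo_m)\to\Gr,\qquad u(A)=\begin{pmatrix}1&\pi^{-m}A\\0&1\end{pmatrix}L_0 ,$$
using any lift of $A$. The set $u^{-1}(\overline{\Gr^\lambda}\setminus V)$ is closed and does not contain $0$. Choose a function $f$ on $M_{a\times b}(\fo_m)$ which vanishes on this set and satisfies $f(0)\ne0$. Put
$$\MM=\{(A_1,A_2)\in M_{a\times r}(\fo_m)\times M_{r\times b}(\fo_m): f(A_1A_2)\ne0\}.$$
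The group $\Gamma_m$ acts on $\MM$ by $g(A_1,A_2)=(A_1g^{-1},gA_2)$, and it fixes the origin.

Let $P_1\subset\MM$ be the locus where both matrices have rank $r$ modulo $\pi$. Its complement has codimension at least $\min(a,b)-r+1>2r$. Normalizing an invertible $r\times r$ submatrix of $A_2$, we see that $P_1$ is a Zariski locally trivial $\Gamma_m$-torsor over a scheme $Q$. By Lemma \ref{lem:inj}, the image of $y_m$ in $H^{2r}(Q,\cO)$ is nonzero.

Let $(A_1,A_2)$ be a $k$-point of $P_1$, and put $L=u(A_1A_2)$. By row and column operations, $A_1A_2$ can be brought to the form $\left(\begin{smallmatrix}I_r&0\\0&0\end{smallmatrix}\right)$. The matrix $\left(\begin{smallmatrix}1&\pi^{-m}\\0&1\end{smallmatrix}\right)$ has elementary divisors $\pi^m$ and $\pi^{-m}$, so $L\in\Gr^\lambda$. By the choice of $f$, we obtain a morphism
$$q:Q\to V\cap\Gr^\lambda .$$
Since $A_1$ is split injective, we have
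$$L\cap L_0=\{(v,w)\in\fo^a\oplus\fo^b: A_2w\equiv0 \bmod \pi^m\}.$$
So $\rho\circ q$ is induced by the equivariant map $P_1\to P$ which sends $(A_1,A_2)$ to the block matrix $(0\ \ A_2)$. Therefore $q^*\rho^*y_B$ is the image of $y_m$ in $H^{2r}(Q,\cO)$, which is nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:local}]
Let $Z$ be a model of $\overline{\Gr^\lambda}$, and let $U\subset Z$ be the corresponding model of $\Gr^\lambda$. By Lemma \ref{lem:transfer}, $\rho^*y_B$ comes from a fixed class on $U$. By Proposition \ref{prop:local}, this class has nonzero image in
$$\varinjlim_{V\ni L_0}H^{2r}(U\cap V,\cO)=H^{2r}(U\times_Z\Spec\cO_{Z,L_0},\cO).$$
By Lemma \ref{lem:splinter}, $\cO_{Z,L_0}$ is not a splinter.
\end{proof}

A morphism of perfect varieties $Y\to Y_1$ is \emph{perfectly smooth} if $Y$ is locally \'etale over a perfect affine space over $Y_1$. Two pointed perfect varieties are \emph{smoothly equivalent} if a third one has perfectly smooth pointed morphisms to both.

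\begin{Corollary}\label{cor:equiv}
For $\lambda$ as above, $(\overline{\Gr^\lambda},L_0)$ is not smoothly equivalent to the perfection of a pointed strongly $F$-regular variety. In particular, this singularity does not occur on any spherical Schubert variety for $GL_N$, or for a split simply-connected group, over $k((t))$.
\end{Corollary}

\begin{proof}
Suppose that $(Y,z)$ gives such an equivalence. Strong $F$-regularity is preserved by passing to a smooth scheme over the given variety. So some affine neighbourhood of $z$ has a strongly $F$-regular model, and this model is a splinter.

On the other hand, $\cO_{Y,z}$ is faithfully flat over the local ring of $\overline{\Gr^\lambda}$ at $L_0$. By flat base change and Proposition \ref{prop:local}, the pullback of $\rho^*y_B$ is nonzero on the preimage of $\Gr^\lambda$ in every neighbourhood of $z$. This contradicts Lemmas \ref{lem:transfer} and \ref{lem:splinter}.

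The last statement follows because those Schubert varieties are globally $F$-regular \cite{C}.
\end{proof}

\end{document}
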